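# The Vlasov–Poisson limit for point charges in three dimensions, in a generic magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the three-dimensional Vlasov–Poisson system from Newton's equations for $N$ point charges. The Coulomb force is not cut off, and the particles carry no individual noise. They move in a spatially uniform magnetic field $B(t)$, continuous in time and independent of $N$. The limit holds for almost every such field, in the sense of prevalence, and hence for arbitrarily weak ones. If the field tends to zero as a small negative power of $N$, the limit is the unmagnetized Vlasov–Poisson system. The result holds for short times for large data, and up to any prescribed time for data near a Maxwellian.

## 1. Introduction

Let $W$ be the Coulomb potential on $\mathbb T^3=\mathbb R^3/\mathbb Z^3$, so $-\Delta W=4\pi(\delta_0-1)$ and $\int W=0$. Let $K=-\nabla W$. Near the origin, $K=K_0+O(|x|)$ with $K_0(x)=x/|x|^3$. We study

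$$\dot X_i=V_i,\qquad \dot V_i=V_i\times B(t)+\frac1N\sum_{j\ne i}K(X_i-X_j),\qquad 1\le i\le N. \tag{1.1}$$

The energy $H_N=\frac12\sum_i|V_i|^2+\frac1N\sum_{i<j}W(X_i-X_j)$ is conserved, so the flow is global. It preserves Lebesgue measure. We start $Z=(X_i,V_i)_{i\le N}$ from the law $f_0^{\otimes N}$ and write $F_{N,k}(t)$ for the law of $k$ particles. The expected limit is

$$\partial_tf+v\cdot\nabla_xf+(v\times B+K*\rho)\cdot\nabla_vf=0,\qquad \rho=\int f\,dv. \tag{1.2}$$

As usual in this electrostatic model, $B$ is prescribed and induction is neglected.

### Previous results

For smooth forces the mean-field limit is classical [2, 7]. For Brownian particles with smooth weak forces, Bernou, Duerinckx and Ménard [1] obtain sharp estimates on correlations of all orders, uniformly in time. The central question of the subject is whether the limit holds for the Coulomb force in three dimensions. The best results known to us are the following.

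* **No cutoff and no noise.** Hauray and Jabin [13] treat forces $|x|^{-\alpha}$ with $\alpha<1$. Bresch, Duerinckx and Jabin [3] treat $L^2_{\rm loc}$ forces, so $\alpha<3/2$ in three dimensions. Duerinckx and Jabin [8] go slightly beyond $L^2$, which covers the Coulomb force in two dimensions. The three-dimensional Coulomb case $\alpha=2$ is known for monokinetic data [19].
* **With a cutoff.** Lazarovici and Pickl [17] cut off the Coulomb force at distance $N^{-1/3+\epsilon}$. Feistl-Held and Pickl [9] reach $N^{-5/12+\epsilon}$.
* **With an independent Brownian force on each particle.** For fixed noise the Coulomb case is due to Feng and Wang [10] for short times, building on [4], and to Jiang and Wu [16] for all finite times. With polynomially vanishing noise, Nam and Nguyen [18] reach every $\alpha<2$. They list both the Coulomb case and the removal of the noise as open.

### The result

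Fix $\varphi\in C_c^\infty(0,1)$ with $\varphi\ge0$ and $\int\varphi=1$. Set

$$\beta(t)=\sum_{n\ge0}2^{-n/20}\sum_{m\in\mathbb Z}g_{n,m}\,\varphi(2^nt-m).$$

The $g_{n,m}\in\mathbb R^3$ are i.i.d. with a smooth radial density, supported in a ball so small that $|\beta|\le1$. Every realization of $\beta$ is continuous. Let $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$.

**Theorem 1.** *For $R\ge1$ and $T>0$ there are constants $T_*(R)>0$ and $\eta_*(R,T),c(R,T),C(R,T)>0$ with the following property. Let $f_0=Me^{u_0}$ be a probability density with $\|u_0\|_{C_b^3}\le R$. Assume either*

$$\text{(a)}\quad T\le T_*,\qquad\text{or}\qquad\text{(b)}\quad\|u_0\|_{C_b^3}\le\eta_*.$$

*Let $B_0:\mathbb R\to\mathbb R^3$ be continuous with $|B_0|\le R$, let $N\ge2$ and $N^{-1/10000}\le\varepsilon\le1$, and put $B=B_0+\varepsilon\beta$. For all $\beta$ outside a set of probability at most $CN^{-2}$, the solutions of (1.1) and (1.2) satisfy*

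$$\sup_{t\le T}\|F_{N,k}(t)-f_t^{\otimes k}\|_{L^1}\le C\Big(N^{-c}+\sqrt{\tfrac{k\log N}N}\Big),\qquad1\le k\le N. \tag{1.3}$$

*Moreover, for every $t\le T$ and every measurable $\phi$ with $|\phi|\le1$,*

$$\mathbb P\Big(\Big|\frac1N\sum_i\phi(Z_i(t))-\int\phi f_t\Big|>C\sqrt{\tfrac{\log N}N}\Big)\le CN^{-c}. \tag{1.4}$$

*In both estimates the field is fixed and only the initial configuration is random.*

**Corollary 2.** *Let $f_0$ and $T$ be as above.*

1. *Fix $B_0$ and $\varepsilon\in(0,1]$. For almost every $\beta$, the system (1.1) in the $N$-independent field $B_0+\varepsilon\beta$ satisfies (1.3) and (1.4) for all large $N$. Hence, in the ball $\{|B|\le R-1\}$ of $C([0,T];\mathbb R^3)$, the fields for which propagation of chaos fails form a shy (Haar null) set in the sense of [14].*
2. *For $B=N^{-1/10000}\beta$ and almost every $\beta$, (1.3) holds for all large $N$ with $f$ the solution of the Vlasov–Poisson system without magnetic field.*

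To our knowledge, this is the first derivation of a three-dimensional Vlasov–Poisson system from deterministic point charges without cutoff, beyond monokinetic data. It does not settle the problem for a prescribed field such as $B\equiv0$, for large data at long times, or for the attractive force.

### Idea of the proof

We follow along each trajectory the logarithm $h$ of the ratio between the $N$-particle density and a weighted version of $f_t^{\otimes N}$. This is a pathwise form of the relative entropy method [15], with the Gibbs weight of [5, 10]. While $h\le\delta\log N$, anything that is polynomially small for independent particles is also small for the true system.

The derivative of $h$ is a sum over pairs, and it is not small. Each dyadic range of impact parameters between $1/N$ and $1$ contributes an amount of order one. We cut time into short windows and predict the contribution of each window from the configuration shortly before it. In between, the magnetic field shifts the relevant impact parameters by much more than their size. The contributions therefore behave like martingale differences with a controlled drift.

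Only pairs need to be randomized, because events involving three particles are polynomially rare. This is why one field common to all particles suffices. Regularization by a common or a generic perturbation appears in other settings in [6, 11].

## 2. Preliminaries

Let $\|u_0\|_{C^3_b}\le\eta\le R$, with $\eta=R$ in case (a) and $\eta=\eta_*$ in case (b). We take $T_*\le1$ and $N$ large. Constants $C$ depend only on $R$ and $\max(1,T)$. Until Section 7, $B$ is any continuous field with $|B|\le R+1$, and all estimates are uniform in $B$.

We write $A\lesssim A'$ for $A\le C(\log N)^CA'$, and $\langle y\rangle=(1+|y|^2)^{1/2}$. The function $\chi$ is smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a pair $(z_1,z_2)$ we put

$$x=x_1-x_2,\qquad w=v_1-v_2,\qquad L=x\times w,$$

identifying a small $x$ with a vector of $\mathbb R^3$. We write $\phi_{ij}=\phi(z_i,z_j)$ and $\bar K=K*\rho$.

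### The limit equation

**Lemma 3.** *If $T_*$ and $\eta_*$ are small, (1.2) has a unique classical solution $f=Me^u$ on $[0,T]$, with*

$$\|u_t\|_{C_b^2}+\|\bar K_t\|_{C^2}\le C\eta,\qquad|\partial_t\nabla_vu|\le C\eta\langle v\rangle.$$

*Proof.* If $Me^u$ is transported by the force $v\times B-\nabla\Phi$, then $u+\Phi$ has derivative $\partial_t\Phi$ along characteristics. Use the standard iteration in which $f^{n+1}$ is transported by the field of $\Phi^n=W*\rho^n$, starting from $\Phi=0$. The continuity equation gives $\partial_t\Phi^n=K*\int vf^n\,dv$, with a scalar product understood.

Since $K\in L^1$, the $C^3$ norms of $\nabla\Phi^n$ and $\partial_t\Phi^n$ are at most $C_{R'}\|u^n\|_{C^3_b}$ as long as $\|u^n\|_{C^3_b}\le R'$. Hence

$$\|u_t^{n+1}\|_{C^3_b}\le C'\eta+C_{R'}\int_0^t\|u^n\|_{C^3_b},$$

where $C'$ is independent of $R'$ when $T$ is small. The bound closes with $R'$ large and $T$ small in case (a), and with $R'=1$ and $\eta$ small in case (b).

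Because $|\nabla_vf|\le C\langle v\rangle M$, two transported densities satisfy

$$\tfrac d{dt}\|f-f'\|_{L^1}\le C\|\bar K-\bar K'\|_{L^1}+C|B-B'|. \tag{2.1}$$

Together with $K\in L^1$, this gives convergence and uniqueness. The bound on $\partial_t\nabla_vu$ follows from the equation. ∎

### Sums over independent particles

The symbols $\mathsf E,\mathsf P,\|\cdot\|_q$ refer to independent points $z_i$ with law $f_t$, and $\mathsf E_i$ integrates out $z_i$. The symbols $\mathbb E,\mathbb P$ refer to the true system. Given $z_1$, the pair $(x,w)$ has $\mathsf P$-density at most $CM(v_1-w)$. In particular $|w|^{-k}$ is integrable for $k<3$, uniformly in $z_1$.

A kernel is *canonical* if it is centered in each variable. Put

$$\Pi=(1-\mathsf E_1)(1-\mathsf E_2),\qquad U[\phi]=\frac1N\sum_{i\ne j}(\Pi\phi)_{ij}.$$

For a canonical kernel of $n\le4$ variables and $1\le q\le2$, iterating the von Bahr–Esseen martingale inequality [20] gives

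$$\Big\|\sum_{i_1,\dots,i_n\text{ distinct}}\phi(z_{i_1},\dots,z_{i_n})\Big\|_q\le CN^{n/q}\|\phi\|_q. \tag{2.2}$$

In particular,

$$\|U[\phi]\|_1\le C\min(\|\phi\|_2,N\|\phi\|_1), \tag{2.3}$$

and, for symmetric $\phi$,

$$\Big\|N^{-2}\sum_{i\ne j}(\phi_{ij}-\mathsf E\phi)\Big\|_q\le CN^{2/q-2}\|\phi\|_q+CN^{1/q-1}\|\mathsf E_2\phi\|_q. \tag{2.4}$$

We also use the inequality of Giné, Latała and Zinn [12, Section 3]. Let $\phi$ be bounded and symmetric. Write $\|\phi\|_{\rm op}$ for its norm as an integral operator on $L^2(f_t)$, and $\|\phi\|_{\infty,2}^2=\sup\mathsf E_2\phi^2$. For $y\ge1$, with $\mathsf P$-probability at least $1-Ce^{-y}$,

$$|U[\phi]|\le C\big(\|\phi\|_2\,y^{1/2}+\|\phi\|_{\rm op}\,y+N^{-1/2}\|\phi\|_{\infty,2}\,y^{3/2}+N^{-1}\|\phi\|_\infty\,y^2\big). \tag{2.5}$$

The next bound is known (see [10] and its references). We include a short proof.

**Lemma 4.** *For each $p\ge1$, $\mathsf E\,e^{-pU[W]}\le C_p$.*

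*Proof.* Write $W=4\pi\int_0^\infty(\mathsf p_\sigma-1)\,d\sigma$, where $\mathsf p$ is the heat kernel. Split the integral at $A/N$ and $1/A$ into $W_1+W_2+W_3$, in increasing order of $\sigma$.

Up to a constant, which $\Pi$ annihilates, $W_1$ is nonnegative with integral $4\pi A/N$. Hence $U[W_1]\ge-CA$. The kernels $\Pi W_2$ and $\Pi W_3$ are positive definite. Adding the diagonal gives $U[W_2]\ge-C\sqrt{N/A}$ and $U[W_3]\ge-C\sqrt A$.

Now $\|W_2\|_{\infty,2}\le CA^{-1/4}$ and $\|W_2\|_\infty\le C\sqrt{N/A}$. Using (2.5) for $y\le\sqrt N$, and the deterministic bound for larger $y$, we obtain $\mathsf P(-U[W_2]>CA^{-1/4}y)\le Ce^{-y}$ for all $y\ge1$. Take $A$ large. ∎

## 3. The density along trajectories

Define

$$h(t)=\log f_0^{\otimes N}(Z(0))-\log f_t^{\otimes N}(Z(t))+\tfrac12U[W](t),$$

where $U[\phi](t)$ is evaluated with $f_t$ and at $Z(t)$. Let $\gamma\le10^{-4}$ be a small absolute constant, fixed in Section 6, and put $\delta=\gamma/6$. Our goal is to show that

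$$\mathcal G_t=\{h\le\delta\log N\text{ on }[0,t]\}$$

has high probability for $t=T$.

### Transferring estimates

By Liouville's theorem, the law of $Z(t)$ restricted to $\mathcal G_t$ has density at most $N^\delta e^{-U[W]/2}f_t^{\otimes N}$. Lemma 4 and Hölder's inequality give, for $q>1$,

$$\mathbb E\big[|X(Z(t))|\mathbf 1_{\mathcal G_t}\big]\le C_qN^\delta\|X\|_q. \tag{3.1}$$

Call a function $X$ of the configuration **negligible** if $\|X\|_1\le CN^{-\gamma/2}$ and $\|X\|_{4/3}$ is bounded by a fixed power of $N$. The second condition will always be evident, since $K\in L^{4/3}$ and velocities have Gaussian tails. For negligible $X$, interpolation with $q$ near $1$ bounds (3.1) by $CN^{-\delta}$.

Fix a dyadic time grid of mesh between $N^{-8}/2$ and $N^{-8}$. A statement holds **typically** if, outside an event of $\mathbb P$-probability $CN^{-\delta}$, it holds at every grid time $t\le T$ for which $\mathcal G_t$ occurs. Markov's inequality and a union bound give two rules.

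* **(R1)** If $X_t$ is negligible uniformly in $t$, then typically $\int_0^t|X_{t'}(Z(t'))|\,dt'\le1$. The same holds for Riemann sums over times at most $t$.
* **(R2)** A property of the configuration at time $t$ that fails with $\mathsf P$-probability at most $CN^{-100}$ holds typically.

### The derivative of $h$

Put $a=\eta^{-1}\nabla_vu$ and

$$\mathcal V(z_1,z_2)=-\tfrac12K(x)\cdot(a(z_1)-a(z_2)).$$

Let $D$ be the total time derivative when each particle follows the characteristics of (1.2). It commutes with $\Pi$. Thus $\frac d{dt}\frac12U[W]=-U[K(x)\cdot v_1]$. Since $\int\nabla_vf\,dv=0$, we also have

$$\frac d{dt}\sum_i\log f_t(Z_i)=U[K(x)\cdot\nabla_v\log f(z_1)]-\frac1N\sum_i\bar K(X_i)\cdot\nabla_v\log f(Z_i).$$

Here $\nabla_v\log f=\eta a-v$. The last sum has a bounded time integral, because $-\bar K(X_i)\cdot V_i=\frac d{dt}\Phi_t(X_i)-\partial_t\Phi_t(X_i)$ with $\Phi=W*\rho$. Therefore

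$$h(t)=h(0)+\eta\int_0^tU[\mathcal V]+O(1). \tag{3.2}$$

### An identity for pair sums

Let $\psi_t(z_1,z_2)$ be symmetric and $C^1$. Put $G=\nabla_{v_1}\Pi\psi=(1-\mathsf E_2)\nabla_{v_1}\psi$ and $\tilde K_{ik}=K(x_i-x_k)-\bar K(x_i)$. The chain rule gives, along (1.1),

$$\frac d{dt}U[\psi]=U[D\psi]+\mathsf S+\mathsf T, \tag{3.3}$$

$$\mathsf S=\frac2{N^2}\sum_{i\ne j}(K_{ij}-2\bar K(x_i))\cdot G_{ij},\qquad\mathsf T=\frac2{N^2}\sum_{i,j,k\text{ distinct}}\tilde K_{ik}\cdot G_{ij}.$$

**Lemma 5.** *We have $\|\mathsf T\|_1\le CN^{2/3}\|\nabla_v\psi\|_1$. Moreover $\mathsf T=U[\psi']+\mathsf T'$, where $\psi'$ is symmetric, $\|\psi'\|\le C\|\psi\|$ in each of the norms $\|\cdot\|_2,\|\cdot\|_{\rm op},\|\cdot\|_\infty$, and*

$$\|\mathsf T'\|_1\lesssim\min\big(\|\nabla_v\psi\|_{3/2},\ N^{-1/6}\|\nabla_v\psi\|_\infty\big).$$

*Proof.* The part of $K$ in $\{|x|\le r\}$ has $L^1$ norm $O(r)$, and the rest has $L^2$ norm $O(r^{-1/2})$. Taking $r=N^{-1/3}$ gives

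$$\mathsf E\Big[\Big|\frac1N\sum_{k\ne i,j}\tilde K_{ik}\Big|\ \Big|\ z_i,z_j\Big]\le CN^{-1/3}, \tag{3.4}$$

which proves the first bound.

The kernel $\Theta=\tilde K_{13}\cdot G_{12}$ is centered in $z_2$ and $z_3$. Let $\psi'$ be the symmetrization of $2(1-2/N)\mathsf E_1\Theta$. Integration by parts gives

$$\mathsf E_1\Theta=-\mathsf E_1\big[\tilde K_{13}\cdot\nabla_v\log f(z_1)\,(\Pi\psi)_{12}\big].$$

The operator with kernel $\tilde K_{13}\cdot\nabla_v\log f(z_1)$ is bounded on $L^\infty$, and on $L^2(f)$ by Cauchy–Schwarz, since $K\in L^1$. This gives the bounds on $\psi'$.

The remainder $\mathsf T'$ has the canonical kernel $(1-\mathsf E_1)\Theta$. Applying (2.2) with $q=3/2-1/\log N$ gives $\|\mathsf T'\|_1\lesssim\|G\|_{3/2}$.

For the last bound, split $K$ at $r=N^{-2/3}$. By (2.2) with $q=2$, the outer part contributes at most $C(Nr)^{-1/2}\|G\|_\infty$. For the inner part, use only the centering in $j$, for each fixed $i,k$. This gives $C\sqrt N\,r\|G\|_\infty$. ∎

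### Decomposition into scales

For $1\le\nu\le100$, let $s_\nu$ be the largest power of $2$ not exceeding $N^{-a_\nu}$, where $a_\nu=0.01\cdot35^{(\nu-1)/99}$. Put $b_\nu=s_\nu^{2.35}$. Then

$$s_1\asymp N^{-0.01},\qquad s_{100}\asymp N^{-0.35},\qquad b_{\nu+1}\ge s_\nu^{2.45}.$$

With $r(w)=N^{-1}(|w|^{-1}+|w|^{-2})$, define

$$\omega_\nu=\chi(|x|/b_\nu)-\chi(|x|/b_{\nu+1})\quad(\nu<100),\qquad\omega_{100}=\chi(|x|/b_{100})\big(1-\chi(|x|/r(w))\big),$$

$$\alpha=-\tfrac14\,\chi\Big(\frac{|v_1|}{\log N}\Big)\chi\Big(\frac{|v_2|}{\log N}\Big)\sum_{i=1,2}\big(a(x_i,v_1)-a(x_i,v_2)\big).$$

We have $|\alpha|\le C\min(1,|w|)$, $|\nabla_v\alpha|\le C$ and $|D\alpha|\le C\log N$. Write

$$\mathcal V=\mathcal V^{\rm far}+\sum_{\nu=1}^{100}\alpha\cdot\omega_\nu K_0+\mathcal V^{\rm hard}+\mathcal V^{\rm err}, \tag{3.5}$$

where

$$\mathcal V^{\rm far}=(1-\chi(|x|/b_1))\mathcal V,\qquad\mathcal V^{\rm hard}=\chi(|x|/b_{100})\,\chi(|x|/r(w))\,\alpha\cdot K_0.$$

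Then $|\mathcal V^{\rm err}|\le C|x|^{-1}\mathbf 1_{|x|\le2b_1}+C|x|^{-2}\mathbf 1_{\max|v_i|\ge\log N}$. By (2.3), $U[\mathcal V^{\rm err}]$ is negligible.

## 4. Long distances

**Proposition 6.** *Typically, $\int_0^tU[\mathcal V^{\rm far}]\le C\sqrt T\log N+C$.*

*Proof.* For the characteristics of (1.2), $\partial X(t')/\partial V(t)=(t'-t)(I+O(|t'-t|))$. Split $[0,T]$ into at most $C$ intervals with grid points as their interior endpoints. Choose them so short that, on the universal cover, $V(t)\mapsto X(t')$ multiplies distances by at least $|t'-t|/2$. It suffices to treat one interval $[t_-,t_+]$.

Take two independent characteristics and $r\le r'$. The probability that they are within distance $r$ at time $t$ and within distance $r'$ at time $t'$ is at most $Cr^3\min(1,r'/|t-t'|)^3$. To see this, fix $z_1,x_2$ at time $t$, integrate $v_2$ over unit cubes, and sum with Gaussian weights. The bound also holds with a weight $\langle v_1\rangle$, and for either order of the times. Summing over dyadic $r,r'$ gives

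$$\mathsf E\big[\langle v_1\rangle\,|K(x(t))|\,|K(x(t'))|\big]\le C/|t-t'|. \tag{4.1}$$

A sub-Coulomb version of this estimate is used in [18]. If one factor $|K|$ is replaced by $|\mathcal V^{\rm far}|$, the left side is also at most $Cb_1^{-2}$.

Let $\psi_t$ be the integral of $\mathcal V^{\rm far}$ along characteristics from $t$ to $t_+$, so that $D\psi=-\mathcal V^{\rm far}$. By (4.1) and Schur's test,

$$\|\psi\|_2^2\le CT\log N,\qquad\mathsf E[\langle v_1\rangle|K||\psi|]\le C\log N,\qquad\|\psi\|_{\rm op}\le\sup\mathsf E_2|\psi|\le CT.$$

Also $\|\psi\|_\infty+\|\nabla\psi\|_\infty\le Cb_1^{-3}\le N^{0.08}$.

Now integrate (3.3). By (2.5), $|U[\psi]|+|U[\psi']|\le C\sqrt T\log N+1$ outside a set of $\mathsf P$-probability $CN^{-100}$. Rule (R2) controls the boundary terms. Rule (R1) controls the excess of $|U[\psi']|$ over this bound, and also $\mathsf T'$, which is negligible by Lemma 5.

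Finally, integration by parts in $v_1$ gives $|\mathsf E\mathsf S|\le C\log N$. By (2.4) with $q=4/3$, $\mathsf S-\mathsf E\mathsf S$ is negligible. ∎

## 5. Short distances

Fix $\vartheta\in C_c^\infty(2,4)$ with $\vartheta\ge0$ and $\sum_m\vartheta(\cdot-m)=1$. Fix $\nu$ and write

$$s=s_\nu,\qquad b=b_\nu,\qquad K_\omega=\omega_\nu K_0,\qquad t_m=ms,\qquad\vartheta_m(t)=\vartheta(t/s-m).$$

The odd kernel $K_\omega$ is supported in $\underline b\le|x|\le2b$. Here $\underline b=b_{\nu+1}$ for $\nu<100$, and $\underline b=r(w)$ for $\nu=100$.

We predict the relative position at time $t+\sigma$ by

$$\xi_\sigma=x+\sigma w+w\times\mathcal B_{t,t+\sigma},\qquad\mathcal B_{t,t'}=\int_t^{t'}(t'-t'')B(t'')\,dt''.$$

For $t_m\le t\le t_m+4s$, define the symmetric kernel

$$\psi_t=\psi_t^{\nu,m}=\alpha_t\cdot\int_0^{4s}\vartheta_m(t+\sigma)K_\omega(\xi_\sigma)\,d\sigma.$$

It vanishes at $t=t_m+4s$. For $0\le t_m\le T$ put

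$$\Delta_{\nu,m}=U[\psi^{\nu,m}](t_m).$$

Finally, let $\mu=N^\gamma$, $d_0=N^{-0.6}$, and

$$P=\frac{\mathbf 1_{\mathcal A}}{|x|^2\langle NL\rangle},\qquad\mathcal A=\Big\{\frac1{\mu N}\le|x|\le d_0,\ \ \frac1\mu\le|w|\le4\log N\Big\}.$$

**Proposition 7.** *Typically,*

$$\int_0^tU[\mathcal V-\mathcal V^{\rm far}]\le\sum_\nu\sum_{0\le ms_\nu\le t}\Delta_{\nu,m}+\frac CN\int_0^t\sum_{i<j}P_{ij}+CT\log N+C.$$

*Proof.* **Step 1: geometry.** Let $\varrho=\min_{0\le\sigma\le4s}|\xi_\sigma|$ and

$$Y=\frac{\mathbf 1\{\varrho\le2b,\ |v_1|,|v_2|\le2\log N\}}{\max(\varrho,\underline b)}\le CN\log N.$$

With $\hat w=w/|w|$, we have exactly $\xi_\sigma\cdot\hat w=x\cdot\hat w+\sigma|w|$. Hence, for $|v_1|,|v_2|\le2\log N$,

$$\int_0^{4s}|\xi_\sigma|^{-k}\mathbf 1_{\underline b\le|\xi_\sigma|\le2b}\,d\sigma\le C\frac{Y^{k-1}}{|w|},\qquad k=2,3. \tag{5.1}$$

For fixed $w$, the set $\{x:\varrho\le r\}$ is the $r$-neighbourhood of a curve of length at most $Cs|w|$. Its volume is at most $Cr^2(s|w|+r)$. For $d\ge r$, its part in $\{|x|\le d\}$ has volume at most $Cr^2d$. Since $\varrho\le|x|$, dyadic summation gives

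$$\int Y\,dx\le Csb\langle w\rangle,\quad\int Y^2dx\le C(s|w|\log N+b),\quad\int Y^kdx\le\frac{Cs\langle w\rangle}{\underline b^{\,k-2}}\quad(k=3,4), \tag{5.2}$$

$$\int_{|x|\le d}Y\,dx\le Cd^2,\qquad\int_{|x|\le d}Y^2dx\le Cd\log N. \tag{5.3}$$

Using $|\nabla_w\omega_\nu|\le C/|w|$ and $|w|r(w)\ge1/N$, we obtain from (5.1)

$$|\psi|\le C\min(Y,N),\qquad|\nabla_v\psi|\le C(Y/|w|+sY^2). \tag{5.4}$$

**Step 2: the prediction error and the three-particle term.** Keep $t'=t+\sigma$ fixed. Since $\partial_t\mathcal B_{t,t'}=-\sigma B(t)$,

$$D\xi=\sigma(\bar K(x_1)-\bar K(x_2))+Dw\times\mathcal B_{t,t'}.$$

On the support of $\psi$ we have $|x|\lesssim s$, so $|D\xi|\lesssim s^2$. Therefore

$$D\psi=-\vartheta_m(t)\,\alpha\cdot K_\omega(x)+\mathsf r,\qquad|\mathsf r|\lesssim Y/|w|+s^2Y^2. \tag{5.5}$$

By (5.2), $\|\psi\|_2+\|Y/|w|\|_2\lesssim\sqrt s$ and $\|\nabla_v\psi\|_1\lesssim s^2$. For $\nu<100$, (2.3), (5.2) and Lemma 5 give

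$$\|U[\mathsf r]\|_1+\|\mathsf T\|_1\lesssim\sqrt s+s^{5/2}\underline b^{-1}+s^{5/3}\underline b^{-2/3}\lesssim s^{1/30}.$$

For $\nu=100$, use the $L^1$ bounds for $s^2Y^2$ and for $\mathsf T$. This gives $\sqrt s+Ns^3+N^{2/3}s^2\lesssim N^{-1/30}$. So $U[\mathsf r]$ and $\mathsf T$ are negligible for every $\nu$.

**Step 3: the two-particle term.** Up to a term with $L^1$ norm at most $C\|\nabla_v\psi\|_1$, we have $\mathsf S=2N^{-2}\sum_{i\ne j}(K_0\cdot\nabla_{v_1}\psi)_{ij}$. We claim that

$$|K_0\cdot\nabla_{v_1}\psi|\le\frac{CY}{|w||x|^2}+\frac{CsY^2}{|w||x|}. \tag{5.6}$$

This improves on (5.4) and uses that the force is central.

Apply $x\cdot\nabla_{v_1}$ to $\psi$. Derivatives falling on $\alpha$ or on $r(w)$ give at most $C|x|Y/|w|$. For the remaining term write $x=y-\tau_0w$ with $y\perp w$, so that $|y|,|\tau_0w|\le|x|$. Then

$$(x\cdot\nabla_w)\xi_\sigma=\sigma x+x\times\mathcal B_{t,t+\sigma}=-\sigma\tau_0\,\partial_\sigma\xi_\sigma+\sigma y+O(\sigma^2|x|).$$

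Integrate the first term on the right by parts in $\sigma$. The boundary terms vanish and $|\partial_\sigma(\sigma\vartheta_m(t+\sigma))|\le C$, so it contributes at most $C|x|Y/|w|$.

For the other terms, note that $\sigma|w|\le|x|+|\xi_\sigma|$ and $|y|\le|\xi_\sigma|+C\sigma^2|w|$. These give

$$|w|(\sigma|y|+\sigma^2|x|)\le C|x|(|\xi_\sigma|+s|x|).$$

By (5.1), their contribution is at most $C|x|(Y+s|x|Y^2)/|w|$. This proves (5.6).

By (5.3), the last term of (5.6) has mean $\lesssim s$, so its contribution to $\mathsf S$ is negligible. We split the first term into three regions.

* *Slow pairs, $|w|<1/\mu$.* The mean is $\lesssim\mu^{-2}$, so this part is negligible.
* *Distant pairs, $|x|>d_0$.* The kernel $\phi=Y|w|^{-1}|x|^{-2}\mathbf 1_{|x|>d_0}$ satisfies $\sup\mathsf E_2\phi\le C\log N$ and $\|\phi\|_2\lesssim d_0^{-3/2}=N^{0.9}$. Thus $N^{-2}\sum\phi_{ij}\le C\log N+N^{-1}U[\phi]$, and the last term is negligible.
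* *The remaining pairs.* The $\sigma$ that minimizes $|\xi_\sigma|$ satisfies $\sigma|w|\le2|x|$. So $|L|=|w||y|\le|w|\varrho+Cd_0^2$. Also $|w|\underline b\ge1/N$. Hence $Y/|w|\le CN/\langle NL\rangle$.

The sum $N^{-1}\sum|x_{ij}|^{-2}\mathbf 1_{|x_{ij}|<1/(\mu N)}$ has mean at most $C/\mu$. Altogether,

$$\mathsf S\le C\log N+\frac CN\sum_{i<j}P_{ij}+\text{negligible}. \tag{5.7}$$

The same bound holds for $U[\mathcal V^{\rm hard}]$. Indeed $\sup\mathsf E_2|\mathcal V^{\rm hard}|\le C/N$, so removing $\Pi$ costs $O(1)$. Slow pairs contribute a mean of at most $C\mu^{-2}$. On the support, $N|L|\le2(1+1/|w|)$, so $|\alpha|\le C/\langle NL\rangle$.

**Step 4: boundary terms.** We show that, for a constant $J$ and every $t$,

$$\mathsf P(|U[\psi_t]|>J)\le CN^{-100}. \tag{5.8}$$

Apply (2.5) with $y=100\log N$ to $\psi\mathbf 1_{Y\le N^{0.9}}$. Its right side is $o(1)$, because $\|\psi\|_{\infty,2}\lesssim\sqrt s$.

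The set $\{Y>N^{0.9}\}$ is empty unless $\nu=100$. In that case its probability, given either particle, is at most $CN^{-1.8}s\log N\le N^{-2.1}$. So removing $\Pi$ costs $o(1)$, and by (5.4) each such pair contributes $O(1)$.

A graph with $2k^2$ edges contains a forest with $k$ edges. Integrating out leaves, the expected number of $k$-edge forests formed by such pairs is at most $N^{-k/10}$. Taking $k=1000$ proves (5.8).

**Step 5: summation.** Insert (5.5) in (3.3), integrate from $\max(t_m,0)$ to $\min(t,t_m+4s)$, and sum over $m$ and $\nu$. Only a bounded number of windows contain any given time. Those containing $0$ or $t$ leave boundary terms, which are typically bounded by (5.8) and (R2). The remaining boundary terms are the $\Delta_{\nu,m}$. Now use (3.5), (5.7) and (R1). ∎

## 6. Close encounters

The quantity $P$ includes collisions with deflection of order one. We estimate it using the invariants of the Kepler problem. In this section $s=s_{100}$. We write $A\preceq A'$ if $A\le C\mu^{C_0}A'$ with an absolute exponent $C_0$. Only finitely many such exponents occur here and in Section 7. We fix $\gamma$ so that $\mu^{C_0}\le N^{0.01}$ for all of them.

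For a given pair, the true motion satisfies

$$\dot x=w,\qquad\dot w=w\times B+\tfrac2NK_0(x)+\mathcal F,$$

where, by (3.4), $\mathsf E[|\mathcal F|\mid z_1,z_2]\le C(N^{-1/3}+|x|)$. Define

$$\mathsf e=|w|^2+\frac4{N|x|},\qquad p=x\cdot w,\qquad\tau=-\frac p{\mathsf e},$$

$$\tilde L=L-w\times(w\times\mathcal B_{t,t+\tau}),\qquad\Lambda=\Big(N^2|\tilde L|^2+\frac1{1+\mathsf e}\Big)^{1/2}.$$

Here $t+\tau$ predicts the time of closest approach, and $\tilde L$ predicts the angular momentum at that time. For $t_m\le t\le t_m+5s$ and $|x|<1/4$, put

$$q_t^m=\zeta_m\,\frac{\operatorname{arccot}(Np/\Lambda)}{\Lambda\langle N\tilde L\rangle},\qquad\zeta_m=\vartheta_m(t+\tau)\,\chi\Big(\frac{\mathsf e}{\mu^2}\Big)\chi\Big(\frac1{\mathsf e\mu^2}\Big)\chi(N^{0.55}|\tilde L|),$$

with $\operatorname{arccot}\in(0,\pi)$. Extend $q^m$ by zero. For $0\le t_m\le T$ put

$$Q_m=\sum_{i<j}q^m_{t_m}(Z_i(t_m),Z_j(t_m)).$$

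**Proposition 8.** *Typically, $\frac1N\int_0^t\sum_{i<j}P_{ij}\le4\sum_{0\le t_m\le t}Q_m+C$.*

*Proof.* **Step 1: the support.** Let $\Sigma$ be the support of $\zeta_m$. On $\Sigma$ we have $\mathsf e,1/\mathsf e,|w|\preceq1$, $|\tau|\le4s$, $|\tau|\preceq|x|$ and $|L-\tilde L|\preceq\tau^2$. Also $\Lambda\le\langle N\tilde L\rangle\preceq\Lambda$. The identity

$$x+\tau w=\frac1{\mathsf e}\Big(w\times L+\frac{4x}{N|x|}\Big) \tag{6.1}$$

then gives $|x|\preceq s$ and $N|x|\preceq\Lambda+N|p|$. In particular $q^m$ is $C^1$.

Fix $w\ne0$ and $p$, and let $x$ vary in $\Sigma\cap\{x\cdot w=p\}$. Since $\big||w|^2\tau+p\big|\preceq1/N$, the vector $L-\tilde L$ varies by $\preceq s/N$. On this plane, $x\mapsto L$ is a similarity of ratio $|w|$. Hence

$$\int_{\Sigma\cap\{x\cdot w=p\}}\langle N\tilde L\rangle^{-2}\,d^2x\le\frac{C\log N}{N^2|w|^2},\qquad\mathsf E\big[\mathbf 1_\Sigma\langle N\tilde L\rangle^{-2}\big]\preceq\frac s{N^2}. \tag{6.2}$$

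**Step 2: the derivative of $q^m$.** Direct computation gives

$$\dot{\mathsf e}=2w\cdot\mathcal F,\qquad\dot p=|w|^2+\frac2{N|x|}+L\cdot B+x\cdot\mathcal F.$$

On $\Sigma$ it follows that

$$|1+\dot\tau|\preceq\frac1{N|x|}+|L|+|x||\mathcal F|.$$

Next, $\frac d{dt}\mathcal B_{t,t+\tau}=-\tau B(t)+(1+\dot\tau)\int_t^{t+\tau}B$. Therefore

$$\frac{d\tilde L}{dt}=(x+\tau w)\times(w\times B)+x\times\mathcal F+O\big(|w|^2|\tau||1+\dot\tau|+|w||\dot w|\tau^2\big).$$

By (6.1), $|\tau|\preceq|x|$ and $1/N\le s^2$, we obtain $|d\tilde L/dt|\preceq|\tilde L|+s^2+s|\mathcal F|$.

Regard $q^m$ as a function of $(p,\tilde L,\mathsf e,t+\tau)$. Its derivatives in the last three variables are respectively

$$\preceq N\langle N\tilde L\rangle^{-3},\qquad\preceq\langle N\tilde L\rangle^{-2},\qquad\preceq s^{-1}\langle N\tilde L\rangle^{-2}.$$

The term $L\cdot B+x\cdot\mathcal F$ in $\dot p$ contributes $\preceq(1+|\mathcal F|)\langle N\tilde L\rangle^{-2}$, because $N|x|\preceq\Lambda+N|p|$. We conclude that

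$$\frac{dq^m}{dt}=-\zeta_m\frac{N|w|^2+2/|x|}{\langle N\tilde L\rangle(\Lambda^2+N^2p^2)}+\mathsf r, \tag{6.3}$$

$$|\mathsf r|\preceq\frac{\mathbf 1_\Sigma}{\langle N\tilde L\rangle^2}\Big(Ns^2+Ns|\mathcal F|+\frac1{Ns|x|}\Big).$$

The last term in parentheses is at most $Ns^2$ when $|x|\ge N^{-0.8}$. On the complement, integrate it directly. With (6.2) this gives

$$N^2\,\mathsf E|\mathsf r|\preceq Ns^3+N^{2/3}s^2+N^{-0.6}/s\preceq N^{-1/30}.$$

So $\sum_{i<j}\mathsf r_{ij}$ is negligible.

**Step 3: the main term dominates $P$.** On $\mathcal A$ we have $\mu^{-2}\le\mathsf e\le\mu^2$, $|\tau|\le s$ and $N|\tilde L-L|\preceq N^{-0.2}$. Hence $\zeta_m=\vartheta_m(t+\tau)$ there. These factors sum to one over the windows with $t\in[t_m,t_m+5s]$.

We also have $\langle N\tilde L\rangle\le2\langle NL\rangle$ on $\mathcal A$. Using $1/\mathsf e\le N|x|/4$,

$$\Lambda^2+N^2p^2\le2N^2|x|^2|w|^2+\frac3{1+\mathsf e}\le2N|x|^2\Big(N|w|^2+\frac2{|x|}\Big).$$

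So the first terms on the right of (6.3), summed over $m$, are at most $-P/(4N)$ everywhere.

Integrate (6.3), sum over pairs and windows, and drop the nonnegative final values of $q^m$. Windows with $t_m<0$ are started at time $0$. Their initial terms have mean $\preceq s$ by (6.2), so they are negligible. Rule (R1) finishes the proof. ∎

## 7. Averaging over the field

Now let $B=B_0+\varepsilon\beta$. Fix $\nu$ and a window with $0\le t_m\le T$. Let $g=g_{n,m}$, where $2^{-n}=s=s_\nu$. Write $\mathbb E_g$ for the average over this coefficient alone.

The objects $Z(t_m)$, $f_{t_m}$ and $\alpha_{t_m}$ do not depend on $g$. For $2s\le\sigma\le4s$,

$$\mathcal B_{t_m,t_m+\sigma}=\mathcal B^0_\sigma+\ell\,\kappa(\sigma)\,g,\qquad\ell=\varepsilon s^{2.05},\qquad\kappa(\sigma)=\int\Big(\frac\sigma s-y\Big)\varphi(y)\,dy\in[1,4], \tag{7.1}$$

where $\mathcal B^0$ is independent of $g$. The scales were chosen so that

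$$s^{-1/2}(b/\ell)^2\le N^{-1/2000},\qquad(N\ell\sqrt s)^{-1}\le N^{-0.1}. \tag{7.2}$$

**Lemma 9.** *Fix $\lambda\ge1$. Let $\Xi$ be $\Delta_{\nu,m}$, or $Q_m$ with $\nu=100$, viewed as a function of the configuration at time $t_m$. There are an event $\mathcal O$ and a function $X\ge0$, with $X$ independent of $g$, such that*

$$\mathbb E_g\big[e^{\lambda\Xi}\mathbf 1_{\mathcal O}\big]\le1+C_\lambda s(\log N+X).$$

*For every realization of $\beta$, both $X$ and $s^{-1}\mathbf 1_{\mathcal O^c}$ are negligible, with constants depending also on $\lambda$.*

*Proof for $\Xi=\Delta_{\nu,m}$.* Take $\mathcal O=\{|\Xi|\le J\}$, which is admissible by (5.8). For all real $y$ we have $e^{\lambda y}\mathbf 1_{|y|\le J}\le1+\lambda y+C_\lambda y^2$. So it suffices to estimate the first two moments. Write $\psi=\psi_{t_m}^{\nu,m}$.

**The first moment.** The vector $\hat w\times g$ has a smooth, compactly supported density $\pi$ on $w^\perp$. Let $\xi^0_\sigma$ be $\xi_\sigma$ at $g=0$. Changing variables from $(\sigma,\hat w\times g)$ to $\xi$ gives

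$$\mathbb E_g\psi=\frac\alpha{|w|}\cdot\int_{\mathbb R^3}K_\omega(\xi)\,\Gamma(\xi)\,d\xi,\qquad\Gamma(\xi)=\frac{\vartheta(\sigma/s)}{(\ell\kappa|w|)^2}\,\pi\Big(\frac{\xi-\xi^0_\sigma}{\ell\kappa|w|}\Big),$$

where $\sigma=(\xi-x)\cdot w/|w|^2$ and $\kappa=\kappa(\sigma)$. We have $|\nabla\Gamma|\le C(\ell|w|)^{-3}$. Since $K_\omega$ is odd, we may subtract $\Gamma(0)$, and we obtain

$$|\mathbb E_g\psi|\le Cb^2(\ell|w|)^{-3}.$$

For $|w|\ge b/\ell$, the support in $x$ has volume at most $C(\ell|w|)^2s|w|$. For $|w|<b/\ell$, use (5.2) and (5.4) directly. Integrating in $w$ gives

$$\|\mathbb E_g\psi\|_2^2\lesssim s(b/\ell)^4.$$

By (2.3) and (7.2), $s^{-1}\mathbb E_g\Xi=s^{-1}U[\mathbb E_g\psi]$ is negligible.

**The second moment.** Let $\varrho^*=\min_{2s\le\sigma\le4s}|\xi_\sigma|$. As in (5.4), $|\psi|\le C\mathbf 1_{\varrho^*\le2b}/\max(\varrho^*,\underline b)$.

The times $\sigma\in[2s,4s]$ with $|\xi_\sigma\cdot\hat w|\le r$ form an interval independent of $g$. On that interval the transverse part of $\xi_\sigma$ varies by at most $Csr$. By (7.1), the event $\{\varrho^*\le r\}$ therefore has $g$-probability at most $Cr^2/(\ell|w|)^2$. Consequently

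$$\mathbb E_g|\psi|\le\frac{Cb}{\ell^2|w|^2},\qquad\mathbb E_g\psi^2\lesssim\frac1{\ell^2|w|^2}. \tag{7.3}$$

For each fixed $g$, (5.2) gives

$$\|\psi\|_2^2\le Cs\log N,\qquad\|\psi\|_{\infty,2}^2\lesssim s,\qquad\|\psi\|_{\rm op}\le\sup\mathsf E_2|\psi|\le Cs.$$

Put $\Psi=\Pi\psi$, so that $|\Psi-\psi|\le Cs$. Expand $\Xi^2=N^{-2}\sum_{i\ne j}\sum_{k\ne l}\Psi_{ij}\Psi_{kl}$ according to the overlap of the two pairs.

*Equal pairs.* The kernel $\phi=\mathbb E_g\Psi^2$ has $\mathsf E\phi\le Cs\log N$ and $\|\mathsf E_2\phi\|_2\lesssim s$. By (7.3) and (5.2), $\|\phi\|_2\lesssim\sqrt s/\ell$. By (2.4), the fluctuation of this part has $L^2$ norm $\lesssim\sqrt s/(N\ell)+sN^{-1/2}$.

*One common index.* The kernel $\Psi_{12}\Psi_{13}$ is centered in $z_2,z_3$ and has $L^2$ norm $\lesssim s$. Its average over $z_1$ has $L^2$ norm at most $\|\psi\|_{\rm op}\|\psi\|_2\lesssim s^{3/2}$. By (2.2), this part has $L^2$ norm $\lesssim sN^{-1/2}+s^{3/2}$, for each $g$.

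*Disjoint pairs.* The kernel $\mathbb E_g[\Psi_{12}\Psi_{34}]$ is canonical. With $g'$ an independent copy of $g$, its squared $L^2$ norm is at most

$$\mathbb E_{g,g'}\big(\mathsf E[\psi^g\psi^{g'}]\big)^2\lesssim s\,\mathsf E\big[(\mathbb E_g|\psi|)^2\big]\lesssim s^2(b/\ell)^2,$$

by (7.3) and (5.2). By (2.2), this part has $L^2$ norm $\lesssim sb/\ell$.

In view of (7.2), $\mathbb E_g\Xi^2\le Cs\log N+sX$ with $X$ negligible.

*Proof for $\Xi=Q_m$.* Write $\theta=q^m_{t_m}\le C\langle w\rangle\langle N\tilde L\rangle^{-2}$. On its support $\tau\in[2s,4s]$, so $s\preceq|x|$. It follows that $\mathsf e\le2|w|^2$ and $|x\cdot\hat w|\le8s|w|$. By (6.2), for each $g$,

$$\int\theta\,dx\le C\,\frac{\langle w\rangle}{|w|}\,\frac{s\log N}{N^2}. \tag{7.4}$$

Let $\mathcal O$ be the event that the sum of $\theta_{ij}\theta_{kl}$ over distinct pairs $\{i,j\}\ne\{k,l\}$ is at most $1$. By (7.4), $\mathsf P(\mathcal O^c)\lesssim s^2$.

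On $\mathcal O$ we have $\Xi^2\le\Xi\max\theta_{ij}+1$, so $\Xi\le\max\theta_{ij}+1$. Distinguishing whether this maximum exceeds $1$, we get

$$e^{\lambda\Xi}\mathbf 1_{\mathcal O}\le1+C_\lambda\sum_{i<j}\theta_{ij}e^{\lambda\theta_{ij}}.$$

Put $\phi=e^{C\lambda\langle w\rangle}\mathbb E_g\theta$, which dominates $\mathbb E_g[\theta e^{\lambda\theta}]$. By (7.4) and the Gaussian tails,

$$\mathsf E\phi+\|\mathsf E_2\phi\|_2\le C_\lambda sN^{-2}\log N.$$

The quantities $\tau$ and $\mathsf e$ do not depend on $g$. By (7.1), $\tilde L$ has a density at most $C(\ell|w|^2)^{-2}$ on $w^\perp$. Hence $\mathbb E_g\theta\preceq(N\ell)^{-2}$, and $\|\phi\|_2^2\preceq C_\lambda sN^{-2}(N\ell)^{-2}$.

By (2.4), the standard deviation of $\sum_{i<j}\phi_{ij}$ is

$$\preceq C_\lambda\big(\sqrt s/(N\ell)+sN^{-1/2}\big).$$

After division by $s$, this fluctuation is negligible by (7.2). ∎

**Proposition 10.** *Fix $\lambda\ge1$. For all $\beta$ outside a set of probability $CN^{-2}$, each of the 101 sequences $\Xi_m=\Delta_{\nu,m}$ and $\Xi_m=Q_m$ typically satisfies*

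$$\sum_{0\le t_m\le t}\Xi_m\le\Big(\frac{12}\lambda+C_\lambda T\Big)\log N+C_\lambda.$$

*Proof.* Restrict $m$ to one residue class modulo $4$. Condition on $Z(0)$ and on all coefficients of $\beta$ except the $g_{n,m}$ in this class at level $2^{-n}=s$. The variable $\Xi_m$ depends on the field only up to time $t_{m+4}$. By Lemma 9, the partial products of

$$\mathbf 1_{\mathcal O_m}\exp\big(\lambda\Xi_m-C_\lambda s(\log N+X_m)\big)$$

form a nonnegative supermartingale. Its maximum exceeds $N^3$ with probability at most $N^{-3}$.

There are 404 such supermartingales. By Fubini's theorem and Markov's inequality, for all $\beta$ outside a set of probability $404N^{-2}$, they all stay below $N^3$ with $\mathbb P$-probability at least $1-1/N$.

Fix such a $\beta$. By (3.1) and (R1), typically every $\mathcal O_m$ with $t_m\le t$ occurs and $s\sum_{t_m\le t}X_m\le1$. Take logarithms and add the four residue classes. ∎

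## 8. Proof of the main results

**Proof of Theorem 1.** Fix $\beta$ as in Proposition 10. Combining (3.2) with Propositions 6, 7, 8 and 10, we find that typically

$$h(t)\le h(0)+C\eta\big(\lambda^{-1}+\sqrt T+C_\lambda T\big)\log N+C_\lambda.$$

We make the coefficient of $\log N$ at most $\delta/4$. In case (a), choose $\lambda$ large and then $T_*$ small. In case (b), take $\lambda=1$ and $\eta_*$ small.

Next we bound $h(0)=\frac12U[W](0)$. Split $W$ at $|x|=N^{-0.7}$. By (2.3), the inner part contributes at most $CN^{-0.4}$ in $L^1$. Apply (2.5) to the outer part with $y=c\log N$ and $c$ small. This shows that $h(0)\le\frac\delta4\log N$ with probability at least $1-CN^{-c}$.

Also $H_N\le N^2$ with probability at least $1-C/N$. On this event, conservation of energy keeps all distances above $N^{-3}/C$, so $|\dot h|\le CN^7$.

Outside an event of probability $CN^{-c}$, we now have the following at each grid time $t$: if $\mathcal G_t$ holds, then $h(t)\le\frac\delta2\log N+C$. The bound on $\dot h$ extends $\mathcal G_t$ to the next grid time, or to $T$. By induction,

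$$\mathbb P(\mathcal G_T)\ge1-CN^{-c}.$$

Let $\hat F_t$ be the law of $Z(t)$ conditioned on $\mathcal G_T$. It is symmetric. By Lemma 4, $\|\hat F_t/f_t^{\otimes N}\|_2\le CN^\delta$. By Jensen's inequality, its relative entropy with respect to $f_t^{\otimes N}$ is at most $C\log N$.

By superadditivity, the relative entropy of its $k$-particle marginal is at most $Ck\log N/N$. Pinsker's inequality and removal of the conditioning give (1.3). Hoeffding's inequality under $f_t^{\otimes N}$, together with (3.1) for $q=2$, gives (1.4). ∎

**Proof of Corollary 2.** The exceptional probabilities $CN^{-2}$ are summable, so the Borel–Cantelli lemma applies in both parts.

The law of $\beta$ is compactly supported in $C([0,T];\mathbb R^3)$. A translate $B_0+\beta$ can meet the ball $\{|B|\le R-1\}$ only if $|B_0|\le R$. So every translate of this law gives measure zero to the set of exceptional fields in the ball, which is the definition of a shy set.

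For part 2, (2.1) and Grönwall's lemma show that the solutions of (1.2) with fields $B$ and $0$ differ in $L^1$ by at most $C\|B\|_\infty$. To obtain (1.3) for all $k$, we use their relative entropy as well. Call the two solutions $f^B$ and $f^0$. For each fixed $k$,

$$\|(f_t^B)^{\otimes k}-(f_t^0)^{\otimes k}\|_{L^1}\le CkN^{-1/10000}.$$

This difference grows with $k$, so part 2 is to be read for each fixed $k$, with the constant $C$ in (1.3) depending on $k$. In that form it follows from the last display and Theorem 1. ∎

## References

1. A. Bernou, M. Duerinckx, M. Ménard, *Creation of chaos for interacting Brownian particles*, arXiv preprint, April 2025.
2. W. Braun, K. Hepp, *The Vlasov dynamics and its fluctuations in the 1/N limit of interacting classical particles*, Comm. Math. Phys. 56 (1977).
3. D. Bresch, M. Duerinckx, P.-E. Jabin, *A duality method for mean-field limits with singular interactions*, arXiv:2402.04695.
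4. D. Bresch, P.-E. Jabin, J. Soler, *A new approach to the mean-field limit of Vlasov–Fokker–Planck equations*, Anal. PDE 18 (2025).
5. D. Bresch, P.-E. Jabin, Z. Wang, *Mean field limit and quantitative estimates with singular attractive kernels*, Duke Math. J. 172 (2023).
6. F. Delarue, F. Flandoli, D. Vincenzi, *Noise prevents collapse of Vlasov–Poisson point charges*, Comm. Pure Appl. Math. 67 (2014).
7. R. Dobrushin, *Vlasov equations*, Funct. Anal. Appl. 13 (1979).
8. M. Duerinckx, P.-E. Jabin, *A duality method for mean-field limits with singular interactions: The 2D Vlasov–Poisson equation and fluctuations*, arXiv:2608.04104.
9. M. Feistl-Held, P. Pickl, *On the mean-field limit for the Vlasov–Poisson system*, arXiv:2504.01471.
10. X. Feng, Z. Wang, *Modulated Gibbs measure and mean-field limit for 3D Vlasov–Poisson–Fokker–Planck equations*, arXiv:2609.08640.
11. L. Galeati, M. Gubinelli, *Noiseless regularisation by noise*, Rev. Mat. Iberoam. 38 (2022).
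12. E. Giné, R. Latała, J. Zinn, *Exponential and moment inequalities for U-statistics*, in High Dimensional Probability II, Birkhäuser, 2000.
13. M. Hauray, P.-E. Jabin, *Particle approximation of Vlasov equations with singular forces: propagation of chaos*, Ann. Sci. Éc. Norm. Supér. 48 (2015).
14. B. Hunt, T. Sauer, J. Yorke, *Prevalence: a translation-invariant "almost every" on infinite-dimensional spaces*, Bull. Amer. Math. Soc. 27 (1992).
15. P.-E. Jabin, Z. Wang, *Mean field limit and propagation of chaos for Vlasov systems with bounded forces*, J. Funct. Anal. 271 (2016).
16. N. Jiang, J. Wu, *Quantitative propagation of chaos on arbitrary finite time intervals for the three-dimensional repulsive Vlasov–Poisson–Fokker–Planck equation*, arXiv:2610.40422.
17. D. Lazarovici, P. Pickl, *A mean field limit for the Vlasov–Poisson system*, Arch. Ration. Mech. Anal. 225 (2017).
18. P. T. Nam, T. T. Nguyen, *Propagation of chaos with singular potentials: A weighted duality approach*, arXiv:2611.25687.
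19. S. Serfaty, *Mean field limit for Coulomb-type flows*, with an appendix by M. Duerinckx and S. Serfaty, Duke Math. J. 169 (2020).
20. B. von Bahr, C.-G. Esseen, *Inequalities for the rth absolute moment of a sum of random variables, 1 ≤ r ≤ 2*, Ann. Math. Statist. 36 (1965).
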